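\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hscale=0.72,vscale=0.75]{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{M\"obius rigidity of rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a negatively curved symmetric space of dimension at least $3$ is determined by the cross-ratio of its boundary among all Hadamard manifolds of pinched negative curvature and bounded geometry. No group action is assumed and, unlike in Bourdon's theorem, the curvature bounds are arbitrary. As a consequence, Hamenst\"adt's marked length spectrum rigidity theorem holds for every locally symmetric manifold with full limit set, whether or not its volume is finite. The proof transfers the momentum map of the symmetric space to the other manifold and shows that it is polynomial, and then linear, in the velocity.
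\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rigidity of the cross-ratio}

Let $Y$ be a complete simply connected Riemannian manifold whose curvature is bounded above by a negative constant. Four distinct points of its boundary at infinity $\partial Y$ have a \emph{cross-ratio}
\[
[\xi,\xi',\eta,\eta'] := \exp\big((\xi|\eta')_y+(\xi'|\eta)_y-(\xi|\eta)_y-(\xi'|\eta')_y\big),
\]
where $(\cdot|\cdot)_y$ is the Gromov product. It does not depend on $y\in Y$. Maps preserving the cross-ratio are called \emph{M\"obius}. The \emph{M\"obius rigidity problem} asks whether every M\"obius homeomorphism between two such boundaries extends to an isometry, see \cite{Bourdon,Biswas-15,Biswas-compact}.

For maps that are equivariant under cocompact actions, this is the conjecture of Burns and Katok \cite{Burns-Katok} that a closed negatively curved manifold is determined by its marked length spectrum \cite{Otal-92}. The conjecture was proved for surfaces by Otal \cite{Otal-90} and Croke \cite{Croke}, and for nearby metrics by Guillarmou and Lefeuvre \cite{Guillarmou-Lefeuvre}. Hamenst\"adt \cite{Hamenstadt} proved it when one of the manifolds is locally symmetric, by showing that the volumes agree and applying the entropy rigidity theorem of Besson, Courtois and Gallot \cite{BCG}. All these arguments integrate over the compact quotient.

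Without a group, the main known result is due to Bourdon \cite{Bourdon}. If $\HH$ is a rank one symmetric space whose maximal curvature is $-1$ and $Y$ is a $\mathrm{CAT}(-1)$ space, then any M\"obius embedding $\partial\HH\to\partial Y$ extends to an isometric embedding. The requirement that $Y$ satisfy \emph{the same} upper curvature bound as $\HH$ is a real restriction: it cannot be arranged by rescaling $Y$, since this changes the cross-ratio. For general spaces, Biswas showed that M\"obius maps extend to isometries up to an additive error \cite{Biswas-15,Biswas-24}. His preprints \cite{Biswas-compact,Biswas-surfaces}, which we do not use, address compactly supported deformations and surfaces.

In this article we remove the restriction in Bourdon's theorem. We say that a smooth Riemannian manifold $Y$ is \emph{admissible} if it is complete and simply connected, its sectional curvature is at most $-\kappa^2$ for some $\kappa>0$, and each of the tensors $\nabla^jR$, $j\geq 0$, is bounded, $R$ being the curvature tensor.

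\begin{theorem}\label{theorem:main}
Let $\HH$ be a negatively curved symmetric space of dimension $n\geq 3$, that is, a real, complex or quaternionic hyperbolic space or the Cayley hyperbolic plane. Let $Y$ be an admissible manifold. Then every M\"obius homeomorphism $\partial\HH\to\partial Y$ extends to an isometry $\HH\to Y$.
\end{theorem}

The proof uses the bounds on the derivatives of $R$, and it does not apply when neither space is symmetric.

Recall that the \emph{marked length spectrum} of a Riemannian manifold $M$ assigns to $\gamma\in\pi_1(M)$ the infimum $L(\gamma)$ of the lengths of the loops freely homotopic to $\gamma$.

\begin{corollary}\label{corollary:mls}
Let $M=\Gamma\backslash\HH$ be a locally symmetric manifold, with $\HH$ as above, such that the limit set of $\Gamma$ is $\partial\HH$. Let $M'$ be a manifold of the same dimension whose universal cover is admissible. Then every isomorphism $\pi_1(M)\to\pi_1(M')$ preserving the marked length spectrum is induced by an isometry.
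\end{corollary}

For closed $M$, this gives a proof of Hamenst\"adt's theorem which uses neither volume nor entropy. The corollary also covers manifolds of finite volume, their infinite regular covers with $\Gamma\neq\{1\}$, and doubly degenerate hyperbolic $3$-manifolds. Earlier results on noncompact manifolds include those of Cao \cite{Cao} for surfaces of finite area, of Peign\'e and Sambusetti \cite{Peigne-Sambusetti} for real hyperbolic $M$ of finite volume when $M'$ has curvature at most $-1$, and the local theorem of Guedes Bonthonneau and Lefeuvre \cite{GBL} for manifolds with hyperbolic cusps.

\subsection{First integrals and conformal Killing tensors}

A M\"obius map induces a conjugacy between the geodesic flows, which we show to be smooth with uniform bounds. Let $\mf g$ be the Lie algebra of the isometry group of $\HH$. The momentum map $S\HH\to\mf g$ then becomes a first integral $\mu:SY\to\mf g$. The theorem amounts to proving that $\mu$ is linear in the velocity, for its components are then Killing fields. This is done in three steps.

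\begin{enumerate}
\item The function $\mu$ grows at most exponentially. The Carleman estimate of Paternain and Salo \cite{Paternain-Salo}, a weighted form of the Pestov identity, shows that it is a polynomial in the velocity, of some degree $k$. Its leading term $\mu_k$ is a $\mf g$-valued conformal Killing tensor.
\item If $k>1$, the conjugacy being a contact map forces the values of $\mu_k$ on complex null vectors to come from a conormal variety in a flag manifold. By a transversality argument, $\mu_k$ is then \emph{bounded} on an open cone of $Y$.
\item A trace-free conformal Killing tensor of positive rank that is bounded on an open cone vanishes identically. Hence $k=1$.
\end{enumerate}

\subsection{Outline of the paper}

Section \ref{section:tensors} contains the general results on transport equations and conformal Killing tensors. In Section \ref{section:conjugacy}, we construct the conjugacy and prove that it is smooth. Section \ref{section:momentum} is devoted to the momentum map and ends with the proofs of Theorem \ref{theorem:main} and Corollary \ref{corollary:mls}.

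\section{Transport equations and conformal Killing tensors}\label{section:tensors}

In this section, $(Y,g)$ is an admissible manifold of dimension $n\geq3$, and $X$ is the geodesic vector field on the unit tangent bundle $\pi:SY\to Y$. For $p\in Y$ we set $\rho_p:=(1+d(p,\cdot)^2)^{1/2}$. This function is smooth, and it satisfies $|d\rho_p|\leq 1$ and $\Hess\rho_p\leq C_0\,g$ with $C_0$ independent of $p$.

\subsection{Solutions of exponential growth}

We write $u=\sum_{l\geq0}u_l$ for the expansion of a function on $SY$ in fiberwise spherical harmonics. The \emph{degree} of $u$ is the supremum of the $l$ such that $u_l\neq0$. The estimate of Paternain and Salo \cite[Theorem 1.1]{Paternain-Salo}, applied on large balls, reads as follows. There is a constant $C_n$ such that for all $w\in C^\infty_{\mathrm{comp}}(SY)$, $\tau\geq1$ and $m\geq1$,
\begin{equation}\label{equation:carleman}
\sum_{l\geq m}l^{2\tau}\|w_l\|_{L^2}^2\leq\frac{C_n}{\kappa^2\tau}\sum_{l\geq m+1}l^{2\tau}\|(Xw)_l\|_{L^2}^2 .
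\end{equation}

\begin{lemma}\label{lemma:finite-degree}
Let $u\in C^\infty(SY)$ satisfy $Xu=\lambda u$ with $\lambda\in\R$. Assume that there are $A>0$ and $p\in Y$ such that $|\nabla^ju|\leq C_je^{A\rho_p}$ for all $j\geq0$. Then $u$ has finite degree.
\end{lemma}

\begin{proof}
Set $w:=e^{-N\rho_p}u$. The volume of balls grows at most exponentially, so we can fix $N$ such that $w$ and all its vertical derivatives are in $L^2$. We have $Xw=(\lambda-N\,d\rho_p(v))\,w$. Inserting cutoffs $\chi(\rho_p/r)$ and letting $r\to\infty$, we see that \eqref{equation:carleman} holds for $w$, both sides being finite. Moreover,
\[
\|(Xw)_l\|_{L^2}\leq(|\lambda|+N)\big(\|w_{l-1}\|_{L^2}+\|w_l\|_{L^2}+\|w_{l+1}\|_{L^2}\big).
\]
Take $\tau=m$, so that $l^{2\tau}\leq e^2(l-1)^{2\tau}$ for $l\geq m+1$. The right-hand side of \eqref{equation:carleman} is then at most $C/m$ times the left-hand side, with $C$ independent of $m$. For large $m$, this gives $w_l=0$ for all $l\geq m$.
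\end{proof}

\subsection{Conformal Killing tensors}

We extend $g$ complex bilinearly and consider the bundle of null vectors
\[
\mc N:=\{(y,z)\ |\ z\in T_yY\otimes\C,\ z\neq0,\ g(z,z)=0\}.
\]
A smooth complex symmetric $j$-tensor $u$ is viewed as a homogeneous polynomial in $z$. Its restriction to $\mc N$ vanishes if and only if it is divisible by $g(z,z)$. Thus every such restriction comes from a unique trace-free tensor. Let $\mc K_j$ be the space of the restrictions satisfying
\begin{equation}\label{equation:ckt}
(\nabla_zu)(z)=0\quad\text{on }\mc N .
\end{equation}
This is the space of trace-free \emph{conformal Killing tensors} of rank $j$. Note that $\mc K_i\mc K_j\subset\mc K_{i+j}$. We write $\mc K_{\leq j}:=\bigoplus_{i\leq j}\mc K_i$.

Suppose that $Xu=\lambda u$ and that $u$ has degree $j$. Then $Xu_j$ has no component of degree $j+1$. Viewed as a harmonic polynomial, $u_j$ is therefore a nonzero element of $\mc K_j$.

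By a theorem of Dairbekov and Sharafutdinov \cite[Theorem 1.1]{Dairbekov-Sharafutdinov}, a trace-free conformal Killing tensor of rank $j$ on a connected manifold of dimension $n\geq3$ is zero as soon as its $6j$-jet vanishes at one point. We need the following variant.

\begin{lemma}\label{lemma:order}
If the $9j$-jet of $u\in\mc K_{\leq j}$ vanishes at a point $(y,z)\in\mc N$, then $u=0$. In particular, a nonzero element of $\mc K_{\leq j}$ does not vanish on any open subset of $\mc N$.
\end{lemma}

\begin{proof}
Each homogeneous component $u'$ of $u$ is obtained by applying to $u$ a polynomial of degree $j$ in the Euler vector field. Hence the $8j$-jet of $u'$ vanishes at $(y,z)$. Trivialize $TY$ near $y$ by an orthonormal frame, and pick a null vector $z'$ with $g(z,z')=1$. The map
\[
\{z,z'\}^\perp\ni x\longmapsto z+x-\tfrac12g(x,x)z'
\]
parametrizes a dense set of null directions. For $|\beta|\leq6j$, the pullback of $\partial_y^\beta u'(y,\cdot)$ is a polynomial in $x$ of degree at most $2j$ whose $2j$-jet at $0$ vanishes. It is therefore zero. So the $6j$-jet at $y$ of the trace-free tensor $u'$ vanishes, and $u'=0$.
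\end{proof}

It follows that functional relations between conformal Killing tensors are algebraic. The proof is Siegel's counting argument for meromorphic functions \cite{Siegel}.

\begin{proposition}\label{proposition:siegel}
Let $F=(u^1,\dots,u^N):\mc N\to\C^N$ have components in $\mc K_{\leq j}$, and let $W$ be the Zariski closure of $F(\mc N)$. Then $W$ is irreducible. Moreover, there is an open set $\mc U\subset\mc N$ with Zariski dense image in $W$ such that, for $p\in\mc U$, the point $F(p)$ is a smooth point of $W$ and $T_{F(p)}W$ is the complex span of $dF(T_p\mc N)$.
\end{proposition}

\begin{proof}
If $P$ is a polynomial of degree at most $D$, then $P\circ F\in\mc K_{\leq Dj}$. By Lemma \ref{lemma:order}, the ideal of $W$ is prime, and every nonempty open subset of $\mc N$ has Zariski dense image in $W$.

Let $r$ be the maximal rank over $\C$ of the covectors $du^1,\dots,du^N$. It is attained on an open set. Near a point $p$ of this set, we may assume that $du^1,\dots,du^r$ are independent and span the other $du^i$. Complete the Taylor series of $u^i-u^i(p)$, $i\leq r$, to a system of coordinates for the ring of complex formal power series at $p$. Since $du^i\wedge du^1\wedge\dots\wedge du^r=0$ near $p$, the Taylor series of every $u^i$ only involves the first $r$ coordinates. The $9Dj$-jets at $p$ of the functions $P\circ F$, $\deg P\leq D$, thus span a space of dimension at most $(9Dj+1)^r$. By Lemma \ref{lemma:order}, these jets determine $P|_W$. The Hilbert function of $W$ is therefore $O(D^r)$, that is, $\dim W\leq r$.

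Let $\mc U$ be the nonempty open set on which the rank is $r$ and $F(p)$ is a smooth point of $W$. There, the complex span of $dF(T_p\mc N)$ is an $r$-dimensional subspace of $T_{F(p)}W$, so the two spaces are equal.
\end{proof}

\subsection{Uniqueness on cones}

An \emph{open cone} is the union of the geodesic rays joining a point of $Y$ to a nonempty open subset of $\partial Y$. The next statement is a counterpart of the vanishing theorem for closed manifolds \cite[Theorem 1.6]{Dairbekov-Sharafutdinov}. Nothing is assumed outside the cone.

\begin{proposition}\label{proposition:cone}
Let $u\in\mc K_j$ with $j\geq1$. If the norm of the tensor $u$ is bounded on an open cone, then $u=0$.
\end{proposition}

\begin{proof}
We view $u$ as a function on the orthonormal frame bundle by evaluating it at $z=e_1+ie_2$, and we let $M(y)$ be the maximum of $|u|$ over the frames at $y$. Let $B_1,B_2$ be the horizontal vector fields associated with $e_1,e_2$. Equation \eqref{equation:ckt} says that $(B_1+iB_2)u=0$. Applying $B_1-iB_2$, we find at points where $u\neq0$
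\[
(B_1^2+B_2^2)\log u=-i[B_1,B_2]\log u=i\,(d_z\log u)\big(R(e_1,e_2)z\big).
\]
Suppose that $|u|=M(y)>0$ at the frame considered. Then $z$ maximizes $|u|^2/g(z,\bar z)^j$ on the null cone. Hence $(d_z\log u)(w)=\frac j2g(w,\bar z)$ for $w$ tangent to this cone. As $g(R(e_1,e_2)z,\bar z)=2iK(e_1,e_2)$, where $K$ is the sectional curvature, we obtain at such a frame
\begin{equation}\label{equation:subharmonic}
(B_1^2+B_2^2)\log|u|=-jK(e_1,e_2)\geq j\kappa^2 .
\end{equation}

The complement of the cone, together with the vertex, is star-shaped and hence quasiconvex. In pinched negative curvature, the convex hull of a quasiconvex set lies at bounded distance from that set \cite{Anderson,Bowditch}. Let $\psi$ be the distance to the closure of this hull. Then $\psi$ is convex, and $\Omega:=\{\psi>0\}$ is a nonempty open subset of the cone. We may assume that $M\leq1$ on $\overline\Omega$. Fix $\delta>0$ with $2\delta C_0<j\kappa^2$. We claim that for every $s\geq0$,
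\begin{equation}\label{equation:bootstrap}
Me^{s\psi}\text{ is bounded on }\Omega\quad\Longrightarrow\quad Me^{(s+\delta)\psi}\leq e^\delta\text{ on }\Omega .
\end{equation}

Let $p\in\Omega$ with $M(p)>0$. The function $\log|u|+s\psi-\delta\rho_p$ tends to $-\infty$ at infinity over $\overline\Omega$, so it attains its maximum at a frame over some $y\in\overline\Omega$. Suppose that $y\in\Omega$. By convexity, $\psi$ is touched from below at $y$ by a function which is affine in normal coordinates, and whose Hessian at $y$ thus vanishes. We replace $\psi$ by this function and apply $B_1^2+B_2^2$. With \eqref{equation:subharmonic}, this gives $0\geq j\kappa^2-2\delta C_0$, which is false. Hence $\psi(y)=0$, and so $\rho_p(y)\geq\psi(p)$. We conclude that
\[
\log M(p)+s\psi(p)-\delta\leq\log M(y)-\delta\rho_p(y)\leq-\delta\psi(p),
\]
which proves \eqref{equation:bootstrap}.

Starting from $s=0$ and iterating, we get $M\leq e^{\delta-l\delta\psi}$ on $\Omega$ for every integer $l\geq 1$. Thus $u$ vanishes over $\Omega$, and $u=0$ by Lemma \ref{lemma:order}.
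\end{proof}

\section{Smoothness of the geodesic conjugacy}\label{section:conjugacy}

From now on, $\HH$ and $Y$ are as in Theorem \ref{theorem:main}. They have the same dimension, since their boundaries are homeomorphic. We identify the two boundaries through the M\"obius map and denote them by $\partial$. This sphere carries the smooth structure of $\partial\HH$. We fix $o\in\HH$ and $e_0\in S_o\HH$. We let $G$ be the identity component of the isometry group of $\HH$; it acts transitively on $S\HH$.

\subsection{Definition and coarse properties}

Let $b_\xi$ be the Busemann function of $\HH$ which decreases towards $\xi\in\partial$ and vanishes at $o$. Set $c(\xi,\eta):=-2(\xi|\eta)_o$, a smooth function off the diagonal. The equality of the cross-ratios means that, for $y\in Y$, the function $2(\xi|\eta)_y-2(\xi|\eta)_o$ has the form $b_\xi(y)+b_\eta(y)$. This defines $b_\xi$ on $Y$, where it is a Busemann function centered at $\xi$. For $p$ in either $\HH$ or $Y$, we now have
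\begin{equation}\label{equation:gromov}
b_\xi(p)+b_\eta(p)-c(\xi,\eta)=2(\xi|\eta)_p\geq0,
\end{equation}
with equality if and only if $p$ lies on the geodesic joining $\eta$ to $\xi$. In both spaces,
\begin{equation}\label{equation:distance}
d(p,q)=\max_{\xi\in\partial}|b_\xi(p)-b_\xi(q)| .
\end{equation}

A unit vector $v$ of either space is determined by its forward endpoint $\xi=v^+$, its backward endpoint $\eta=v^-$ and the number $t=b_\eta(\pi v)$. As in \cite{Otal-92,Biswas-15}, we define $\Phi:SY\to S\HH$ to be the identity in the coordinates $(\xi,\eta,t)$. It is a homeomorphism conjugating the geodesic flows.

\begin{lemma}\label{lemma:coarse}
There is $C_1>0$ such that $|b_\zeta(\pi v)-b_\zeta(\pi\Phi v)|\leq C_1$ for all $v\in SY$ and $\zeta\in\partial$. In particular, $|d(\pi v,\pi w)-d(\pi\Phi v,\pi\Phi w)|\leq2C_1$ for all $v,w\in SY$.
\end{lemma}

\begin{proof}
Let $y=\pi v$ and $x=\pi\Phi v$. By \eqref{equation:gromov}, each of $b_{v^\pm}$ takes the same value at $x$ and $y$. So for $\zeta\neq v^\pm$ and for both signs,
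\[
b_\zeta(y)-b_\zeta(x)=2(\zeta|v^\pm)_y-2(\zeta|v^\pm)_x .
\]
Since $(v^+|v^-)_y=0$, Gromov hyperbolicity shows that one of the two numbers $(\zeta|v^\pm)_y$ is at most a fixed constant. This gives the upper bound. The lower bound follows by exchanging $x$ and $y$, and the last claim from \eqref{equation:distance}.
\end{proof}

\subsection{Regularity}

We denote by $\alpha$ the canonical contact form on either unit tangent bundle.

\begin{proposition}\label{proposition:smooth}
The map $\Phi$ is a $C^\infty$ diffeomorphism and $\Phi^*\alpha=\alpha$. Its derivatives of each order are bounded with respect to the Sasaki metrics.
\end{proposition}

\begin{proof}
We use two standard facts about admissible manifolds. First, $\nabla^jb_\xi$ is bounded uniformly in $\xi$ for each $j\geq1$, by the stable manifold theorem \cite[\S6.2]{Katok-Hasselblatt}, and $\Hess b_\xi\geq\kappa$ on $(\nabla b_\xi)^\perp$. Second, if $-\kappa_1^2$ is a lower bound for the curvature, comparison of triangles gives
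\begin{equation}\label{equation:angles}
e^{-\kappa_1(\xi|\eta)_y}\leq\sin\big(\tfrac12\angle_y(\xi,\eta)\big)\leq e^{-\kappa(\xi|\eta)_y}.
\end{equation}

Let $v_0\in SY$ and $y_0=\pi v_0$. After composing the M\"obius map with an element of $G$, we may assume that $\Phi(v_0)=e_0$, with coordinates $(\xi_0,\eta_0,0)$. Below, all the constants and the sizes of all the neighborhoods are independent of $v_0$. A family of maps is called \emph{uniformly smooth} if it is bounded in every $C^j$ norm.

\smallskip
\emph{Step 1: differentiability in $\eta$.} Let $\Xi(y,\eta)$ be the forward endpoint of the geodesic from $\eta$ through $y$. For $y\in B(y_0,1)$, Lemma \ref{lemma:coarse} shows that $(\xi|\eta)_y-(\xi|\eta)_o$ is bounded. Applying \eqref{equation:angles} in $Y$ and in $\HH$, we find that the visual map $S_yY\to\partial$ is uniformly bi-H\"older. Since the Hessians of the Busemann functions are bounded, it follows that $\Xi$ is H\"older on $B(y_0,1)\times\partial$, with some exponent $\beta\in(0,1)$. Also, $\Xi(y,\eta)$ stays away from $\eta$.

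By \eqref{equation:gromov}, with $\xi=\Xi(y,\eta)$ and $\xi'=\Xi(y,\eta')$,
\[
c(\xi,\eta')-c(\xi,\eta)\leq b_{\eta'}(y)-b_\eta(y)\leq c(\xi',\eta')-c(\xi',\eta).
\]
Hence $\eta\mapsto b_\eta(y)$ is uniformly $C^{1+\beta}$, and in fixed charts of $\partial$,
\begin{equation}\label{equation:twist}
\partial_\eta b_\eta(y)=(\partial_\eta c)\big(\Xi(y,\eta),\eta\big).
\end{equation}

\emph{Step 2: smoothness in $y$.} Let $e$ be a coordinate vector of the chart, and set $D_l:=2^l(b_{\eta+2^{-l}e}-b_\eta)$ for large $l$. On $B(y_0,1)$,
\[
\|D_{l+1}-D_l\|_{C^0}\leq C2^{-l\beta},\qquad\|D_{l+1}-D_l\|_{C^N}\leq C_N2^l .
\]
By interpolation, the $C^j$ norm of this difference is $O(2^{-l\beta(1-j/N)+lj/N})$, which is summable in $l$ if $N$ is large. Thus $y\mapsto\partial_\eta b_\eta(y)$ is uniformly smooth.

Formula \eqref{equation:twist} also holds in $\HH$. Since $v=\nabla b_\eta$, differentiating $t=b_\eta(\pi v)$ gives on $S\HH$
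\begin{equation}\label{equation:contact}
\alpha=dt-\partial_\eta c(\xi,\eta)\,d\eta .
\end{equation}
This form is contact, so the matrix $\partial_\xi\partial_\eta c$ is invertible. We can therefore solve \eqref{equation:twist} for $\Xi$. We find that $\Xi(\cdot,\eta)$ is uniformly smooth near $y_0$, for $\eta$ near $\eta_0$. The same holds for $\Xi(\cdot,\xi)$ with $\xi$ near $\xi_0$.

\smallskip
\emph{Step 3: nondegeneracy.} Let $\eta$ be near $\eta_0$, and let $y,y'$ be near $y_0$ with $b_\eta(y)=b_\eta(y')$. Set
\[
s=d(y,y'),\qquad\xi=\Xi(y,\eta),\qquad\xi'=\Xi(y',\eta),\qquad\eta'=\Xi(y',\xi).
\]
Since $\eta=\Xi(y,\xi)$, Step 2 gives $|\eta-\eta'|\leq Cs$. At $y'$, there is equality in \eqref{equation:gromov} for the pairs $(\xi',\eta)$ and $(\xi,\eta')$. Using the inequality for $(\xi',\eta')$, we get
\begin{align*}
b_\xi(y')+b_\eta(y')-c(\xi,\eta)&\leq c(\xi',\eta)+c(\xi,\eta')-c(\xi',\eta')-c(\xi,\eta)\\
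&\leq C|\xi-\xi'|\,|\eta-\eta'| .
\end{align*}
The left-hand side and its differential vanish at $y'=y$. By the lower bound on the Hessians, it is at least $\kappa s^2/2$ for small $s$. Therefore $|\xi-\xi'|\geq s/C$. It follows that the differential of $y\mapsto(\Xi(y,\eta),b_\eta(y))$ has a uniformly bounded inverse near $y_0$.

\smallskip
\emph{Step 4: conclusion.} Let $\gamma(\xi,\eta,t)\in Y$ be the base point of the vector with coordinates $(\xi,\eta,t)$. By Steps 2 and 3 and the inverse function theorem, near $(\xi_0,\eta_0,0)$ the map $\gamma$ is uniformly smooth in $(\xi,t)$ for fixed $\eta$. Exchanging the endpoints, and using $b_\xi(\gamma)=c(\xi,\eta)-t$, it is also uniformly smooth in $(\eta,t)$ for fixed $\xi$. In normal coordinates at $y_0$, all the pure partial derivatives $\partial_i^{2j}\gamma$ are thus bounded. The operator $\sum_i\partial_i^{2j}$ is elliptic for every $j$, so $\gamma$ is uniformly smooth in all the variables. Hence so is $\Phi^{-1}=\partial_t\gamma$.

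We can now differentiate $t=b_\eta(\gamma)$ in $Y$. By \eqref{equation:twist}, formula \eqref{equation:contact} holds on $SY$ as well. So $\Phi^{-1}$ preserves $\alpha$, and hence the Liouville measure. Its Jacobian is $1$, and the inverse function theorem shows that $\Phi$ is uniformly smooth.
\end{proof}

\section{Momentum map and rigidity}\label{section:momentum}

We now apply the results of Section \ref{section:tensors} to two functions on $S\HH$, pulled back by $\Phi$.

\subsection{Two equivariant maps}

Let $K\subset G$ be the stabilizer of $o$. Let $E\in\mf g$ generate the transvections $a_t=\exp(tE)$ along the geodesic of $e_0$, so that the geodesic flow is $\sigma e_0\mapsto\sigma a_te_0$ for $\sigma\in G$. We normalize the Killing form $\langle\cdot,\cdot\rangle$ by $\langle E,E\rangle=1$. Write $\mf g=\mf n^-\oplus\mf g_0\oplus\mf n$ according to the sign of the eigenvalues of $\ad E$. The stabilizer of $\xi_0=e_0^+$ has Lie algebra $\mf p=\mf g_0\oplus\mf n=\mf n^\perp$. For $\xi=\sigma\xi_0$, we set $\mf n_\xi:=\Ad(\sigma)\mf n\otimes\C$.

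Let $V:=\Lambda^{n-1}\mf g$, let $\nu_0$ span the line $\Lambda^{n-1}\mf n\subset V$, and let $h>0$ be the trace of $\ad E$ on $\mf n$. The stabilizer of $e_0$ is compact, and it is connected because $n\geq3$. Hence it fixes $\nu_0$ as well as $E$, and we can define on $S\HH$
\[
\mu(\sigma e_0):=\Ad(\sigma)E\in\mf g,\qquad\nu(\sigma e_0):=\sigma\cdot\nu_0\in V.
\]
The map $\mu$ is the \emph{momentum map}. If $\widetilde A$ is the vector field on $S\HH$ generated by $A\in\mf g$, then
\begin{equation}\label{equation:momentum}
\alpha(\widetilde A)=\langle\mu,A\rangle,\qquad d\nu(\widetilde A)=A\cdot\nu .
\end{equation}

We use the same letters for $\mu\circ\Phi$ and $\nu\circ\Phi$. On $SY$, they satisfy $X\mu=0$ and $X\nu=h\nu$. By equivariance, their derivatives of order $j$ at $\sigma e_0$ are bounded by $C_j$ times the norm of $\sigma$ acting on $\mf g\oplus V$, hence by $C_je^{Ad(o,\sigma o)}$ with $A$ independent of $j$. By Lemma \ref{lemma:coarse} and Proposition \ref{proposition:smooth}, Lemma \ref{lemma:finite-degree} applies to their components. We conclude that on $SY$,
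\begin{equation}\label{equation:degrees}
\mu=\sum_{l\leq k}\mu_l,\qquad\nu=\sum_{l\leq m}\nu_{(l)},\qquad\mu_k\neq0,\quad\nu_{(m)}\neq0 .
\end{equation}
Here $\nu_{(l)}$ is the component of $\nu$ of degree $l$. The components of $\mu_k$ and of $\nu_{(m)}$ belong to $\mc K_k$ and to $\mc K_m$ respectively.

\subsection{The leading terms}

Let $G_\C$ be the adjoint group of $\mf g_\C$, and $P\subset G_\C$ the parabolic subgroup with Lie algebra $\mf p_\C$. The flag manifold $Q:=G_\C/P$ is the orbit of the line $\C\nu_0$ in the projective space of $V_\C$, and $G_\C\cdot\nu_0$ is the cone over $Q$ with its vertex removed. The Killing form identifies $T^*Q$ with the set of pairs $(\sigma P,w)$ such that $w\in\Ad(\sigma)\mf n_\C$. The \emph{conormal variety} of an irreducible subvariety $\Sigma\subset Q$ is the closure in $T^*Q$ of the conormal bundle of its smooth part.

\begin{lemma}\label{lemma:conormal}
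Assume that $k\geq2$. Then there is a conormal variety $\Lambda\subset T^*Q$ whose projection to $\mf g_\C$ contains $\mu_k(\mc N)$.
\end{lemma}

\begin{proof}
Consider
\[
\mc E:=\big\{\big(\sigma\cdot\nu_0,\ \Ad(\sigma)(sE+x),\ s\big)\ \big|\ \sigma\in G_\C,\ x\in\mf n_\C,\ s\in\C\big\}.
\]
Since $P$ fixes $E$ modulo $\mf n_\C$, this is a vector bundle over $G_\C\cdot\nu_0$. It is a closed subvariety of $(V_\C\setminus\{0\})\times\mf g_\C\times\C$. We define an algebraic $1$-form $\theta$ on $\mc E$ as follows. Its value on a tangent vector $(\dot q,\dot w,\dot s)$ at $(q,w,s)$ is $\langle w,A\rangle$, where $A\in\mf g_\C$ is any solution of $A\cdot q=\dot q$. This is well defined, because the annihilator of $\nu_0$ in $\mf g_\C$ is $\mf p_\C\cap E^\perp$. By \eqref{equation:momentum} and Proposition \ref{proposition:smooth}, the map $(\nu,\mu,1)$ sends $SY$ to $\mc E$, and
\begin{equation}\label{equation:theta}
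(\nu,\mu,1)^*\theta=\alpha=g(v,dy).
\end{equation}

By \eqref{equation:degrees}, the maps $\nu$ and $\mu$ extend polynomially to the complex spheres $\{g(z,z)=1\}$. In a local orthonormal trivialization, so do their derivatives in $y$. By analytic continuation in each fiber, at points where $\nu\neq0$ the extension of $(\nu,\mu,1)$ still takes values in $\mc E$, and it still satisfies \eqref{equation:theta} with $z$ in place of $v$.

We now let $z$ tend to infinity. On the smooth manifold
\[
\mc Z:=\{(y,z,\tau)\ |\ z\in T_yY\otimes\C,\ z\neq0,\ \tau\in\C,\ g(z,z)=\tau^2\},
\]
define the smooth map
\[
\widehat F(y,z,\tau):=\Big(\sum_{l\leq m}\tau^{m-l}\nu_{(l)}(y,z),\ \sum_{l\leq k}\tau^{k-l}\mu_l(y,z),\ \tau^k\Big).
\]
For $\tau\neq0$, it equals $(\tau^m\nu(y,z/\tau),\tau^k\mu(y,z/\tau),\tau^k)$. Restrict it to the open set where its first component is nonzero. There it takes values in $\mc E$. Using $E\cdot\nu_0=h\nu_0$, we deduce from \eqref{equation:theta} that
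\[
\widehat F^*\theta=\tau^{k-1}\Big(g(z,dy)+\frac mh\,d\tau\Big).
\]
Both statements hold first for $\tau\neq0$, and then for $\tau=0$ by continuity. The submanifold $\{\tau=0\}$ is $\mc N$, on which $\widehat F$ restricts to $F:=(\nu_{(m)},\mu_k,0)$. Since $k\geq2$, we obtain $F^*\theta=0$ on $\mc N^\circ:=\{\nu_{(m)}\neq0\}\subset\mc N$. This set is dense by Lemma \ref{lemma:order}.

Let $W$ be the Zariski closure of $F(\mc N)$, and let $W^\circ\subset\mc E\cap\{s=0\}$ be the part of $W$ where $q\neq0$. By Proposition \ref{proposition:siegel}, $W^\circ$ is irreducible, and $\theta$ vanishes on its tangent spaces at a Zariski dense set of smooth points. Hence $\theta$ vanishes on the whole smooth part of $W^\circ$.

Let $\Sigma\subset Q$ be the closure of the image of $W^\circ$ under $(q,w,0)\mapsto\C q$, and let $\Lambda$ be its conormal variety. At a general point, this map is a submersion onto the smooth part of $\Sigma$. At such a point, the vanishing of $\theta$ says exactly that the covector $w$ annihilates $T_{\C q}\Sigma$. By density, $(\C q,w)\in\Lambda$ for all $(q,w,0)\in W^\circ$. So $\mu_k(\mc N^\circ)$ lies in the projection of $\Lambda$. This projection is closed because $Q$ is compact, and it therefore contains $\mu_k(\mc N)$.
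\end{proof}

We let $|\cdot|$ be the $K$-invariant Hermitian norm on $\mf g_\C$ given by the Cartan involution at $o$. The eigenspaces of $\ad E$ are orthogonal for this norm.

\begin{lemma}\label{lemma:transverse}
Let $\Lambda\subset T^*Q$ be a conormal variety and let $\mc S\subset\mf g_\C$ be its projection. There are a nonempty open set $U\subset\partial$ and $\varepsilon>0$ such that
\[
\dist(w,\mf n_\xi)\geq\varepsilon|w|\qquad\text{for all }w\in\mc S,\ \xi\in U .
\]
\end{lemma}

\begin{proof}
Choose a finite algebraic Whitney stratification of the underlying variety $\Sigma$ \cite{Whitney}. By Whitney's condition (a), every covector in $\Lambda$ is conormal to the stratum containing its base point. The group $P$ has finitely many orbits in $Q$. By Kleiman's theorem \cite{Kleiman}, for $\sigma$ in a nonempty Zariski open subset of $G_\C$, the translate by $\sigma$ of each orbit is transverse to each stratum. As $G$ is Zariski dense in $G_\C$, we may take $\sigma\in G$. Set $\xi=\sigma\xi_0$.

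Let $(q,w)\in\Lambda$ with $w\in\mf n_\xi$. Since $\mf n_\xi=(\Ad(\sigma)\mf p_\C)^\perp$, the covector $w$ annihilates the tangent space at $q$ to the orbit of $\sigma P\sigma^{-1}$. It also annihilates the tangent space to the stratum through $q$. By transversality, $w=0$.

Thus the closed cone $\mc S$ meets $\mf n_\xi$ only at $0$. The lemma follows from the compactness of $\mc S\cap\{|w|=1\}$ and the continuity of $\xi\mapsto\mf n_\xi$.
\end{proof}

\begin{proposition}\label{proposition:linear}
The map $\mu:SY\to\mf g$ is linear on each fiber.
\end{proposition}

\begin{proof}
The map $\mu$ is odd on $S\HH$, and $\Phi$ commutes with $v\mapsto-v$ by \eqref{equation:gromov}. So $\mu$ is odd on $SY$, and it is enough to exclude $k\geq2$. Assume that $k\geq2$, and let $U$ and $\varepsilon$ be given by Lemmas \ref{lemma:conormal} and \ref{lemma:transverse}. Let $o'$ be the base point of $\Phi^{-1}(e_0)$. We claim that $\mu_k$ is bounded on the open cone over $U$ with vertex $o'$.

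Let $y$ be the point at distance $t$ from $o'$ on the ray towards $\xi\in U$. Write $\xi=\sigma\xi_0$ with $\sigma\in K$. The conjugacy sends this ray to a ray of $\HH$ which ends at $\xi$ and starts within distance $2C_1$ of $o$. By convexity, its point at time $t$ is within distance $2C_1$ of $\sigma a_to$. By Lemma \ref{lemma:coarse}, the whole set $\pi\Phi(S_yY)$ is then within distance $4C_1$ of $\sigma a_to$. In other words, $(\sigma a_t)^{-1}\Phi(S_yY)$ lies in a fixed compact subset of $S\HH$. Hence $\Ad(\sigma a_t)^{-1}\mu$ is bounded on $S_yY$, independently of $y$. The same is true of its component of degree $k$. For a null vector $z$ at $y$ of unit norm, $w:=\mu_k(y,z)$ thus satisfies
\[
|\Ad(a_{-t})\Ad(\sigma^{-1})w|\leq C .
\]
For $t\geq0$, the operator $\Ad(a_{-t})$ preserves $\mf n$ and does not decrease norms on $\mf n^-\oplus\mf g_0$. Therefore
\[
C\geq\dist\big(\Ad(\sigma^{-1})w,\mf n_\C\big)=\dist(w,\mf n_\xi)\geq\varepsilon|w| .
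\]
This proves the claim. Proposition \ref{proposition:cone}, applied to each component of $\mu_k$, gives $\mu_k=0$. This contradicts \eqref{equation:degrees}.
\end{proof}

\subsection{Proof of the M\"obius rigidity}

We can now prove Theorem \ref{theorem:main}.

\begin{proof}
By Proposition \ref{proposition:linear}, for each $A\in\mf g$ there is a vector field $Z_A$ on $Y$ such that $\langle\mu(v),A\rangle=g(Z_A,v)$. This function is invariant under the geodesic flow, so $Z_A$ is a Killing field. The lift of $Z_A$ to $SY$ and the vector field $\Phi^*\widetilde A$ both preserve $\alpha$. By \eqref{equation:momentum}, they have the same contact Hamiltonian, so they coincide. Since $G$ is connected, its action on $SY$ obtained through $\Phi$ comes from an isometric action on $Y$. This action induces the given one on $\partial$.

The compact group $K$ fixes a point $y_*\in Y$. The Gromov products at $y_*$ and at $o$ are both $K$-invariant. By \eqref{equation:gromov}, the function $\xi\mapsto b_\xi(y_*)$ is $K$-invariant, hence constant. The constant is $0$, because both Gromov products have minimum $0$. So the Gromov products at $y_*$ and at $o$ coincide.

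Define $\iota:\HH\to Y$ by $\iota(\sigma o)=\sigma y_*$. By equivariance, the Gromov products at $\iota(x)$ and at $x$ coincide for every $x\in\HH$. Thus $b_\xi\circ\iota=b_\xi$ for all $\xi$, and $\iota$ preserves distances by \eqref{equation:distance}. It is onto, since the two manifolds are complete and have the same dimension. Finally, the identity $b_\xi\circ\iota=b_\xi$ shows that $\iota$ sends rays ending at $\xi$ to rays ending at $\xi$. So $\iota$ extends the M\"obius map.
\end{proof}

\subsection{Proof of the marked length spectrum rigidity}

It remains to deduce Corollary \ref{corollary:mls}. The passage from lengths to cross-ratios is due to Otal \cite{Otal-92}. We recall it to make clear that compactness plays no role.

\begin{proof}
The group $\Gamma$ acts freely and discretely on $\HH$ and on the universal cover $Y$ of $M'$. In both spaces, the hyperbolic elements are those with $L(\gamma)>0$. We write $\gamma^\pm$ for their attracting and repelling fixed points. Two such elements have the same attracting point if and only if they have a common positive power. Matching attracting points thus defines an equivariant injective map $f$ from a subset of $\partial\HH$ to $\partial Y$. This subset is dense by assumption.

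If $\gamma$ and $\delta$ are hyperbolic with no common fixed point, then in either space
\begin{multline*}
\lim_{j\to\infty}\big(L(\gamma^j\delta^j)-jL(\gamma)-jL(\delta)\big)\\
=2\big((\gamma^+|\gamma^-)+(\delta^+|\delta^-)-(\gamma^-|\delta^+)-(\gamma^+|\delta^-)\big).
\end{multline*}
So $f$ preserves the cross-ratio $[\gamma^+,\delta^+,\delta^-,\gamma^-]$. Given four distinct points $\gamma_1^+,\dots,\gamma_4^+$, we apply this to $\gamma=\gamma_1^j\gamma_4^{-j}$ and $\delta=\gamma_2^j\gamma_3^{-j}$. As $j\to\infty$, the quadruple $(\gamma^+,\delta^+,\delta^-,\gamma^-)$ converges to $(\gamma_1^+,\dots,\gamma_4^+)$ in both boundaries. Hence $f$ is M\"obius.

A M\"obius map between bounded metric spaces is quasisymmetric \cite{Vaisala}. Using visual metrics, $f$ therefore extends to an equivariant M\"obius embedding $\partial\HH\to\partial Y$. It is onto by invariance of domain. By Theorem \ref{theorem:main}, it extends to an isometry $\HH\to Y$. This isometry is equivariant, because an isometry is determined by its boundary values. It descends to the required isometry $M\to M'$.
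\end{proof}

\end{document}
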